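\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Tt}{\mathbb T}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Bb}{\mathbb B}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Regular Poisson structures on closed manifolds]
{An $h$-principle for regular Poisson structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bivector field of constant rank $2k$ on a closed $n$-manifold
is homotopic, through bivector fields of the same rank, to an integrable
Poisson structure, provided that its classifying map can be compressed into
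dimension $n-18k-5$. Without this hypothesis, the singular points can be
confined to any neighborhood of the $(18k+5)$-skeleton.
\end{abstract}
\maketitle

\section*{Introduction}

A \textbf{Poisson structure} on a manifold $M$ is a bivector field $\pi$ with
$[\pi,\pi]=0$. We call a bivector field, Poisson or not, \textbf{regular} if
it has constant rank $2k$. Its image is then a symplectic vector bundle
$E\subset TM$, with normal bundle $\nu=TM/E$. Two regular bivector fields are
\textbf{homotopic} if they are joined by a path of regular bivector fields of
the same rank. The \emph{existence problem} of Poisson geometry asks:
\begin{itemize}
\item Which regular bivector fields are homotopic to Poisson structures?
\end{itemize}

The Jacobi identity is overdetermined, and much of the subject is about the
rigidity this causes. Poisson structures have a single local model at regular
points of given rank \cite{Wein}. They are linear around zeros with compact
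semisimple isotropy \cite{Conn}, and Crainic and Fernandes \cite{CrFe3}
explained this by the compactness of an integrating groupoid. In the
flexible direction, the existence problem reduces to Thurston's theory of
foliations when $k=1$ \cite{Thu}, and to Haefliger's theory when $M$ is open
\cite{FeFr}. For closed manifolds and $k\ge2$ we have found only special
constructions in the literature; see Appendix 2. This paper gives a general
existence theorem in high corank.

Let $K$ be a finite simplicial complex. We say that a regular bivector field
is \textbf{induced} by a continuous map $f:M\to K$ if $E\cong f^*E_K$ and
$\nu\cong f^*\nu_K$ for a symplectic vector bundle $E_K$ and a vector bundle
$\nu_K$ over $K$. Equivalently, its classifying map
$M\to BU(k)\times BO(n-2k)$ factors through $f$ up to homotopy.

\begin{theorem}
\label{thm:main}
Let $\pi$ be a regular bivector field of rank $2k$ on a closed manifold of
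dimension $n$. If $\pi$ is induced by a map to a complex $K$ with
\[ \dim K\le n-18k-5,\]
then $\pi$ is homotopic to a $C^\infty$ Poisson structure. This structure can
be chosen integrable, with every leaf a quotient of a symplectic vector space
by a discrete group of translations.
\end{theorem}

The hypothesis is about two vector bundles only. We assume nothing about the
fundamental group, symmetries or fibrations of $M$. We do not assume that $E$
is trivial, or that it is tangent to a foliation.

\begin{corollary}
Let $M$ be a closed $n$-manifold with $TM\cong f^*\tau$, where $\tau$ is a
vector bundle over a complex $K$ of dimension at most $n-18k-5$. For every
symplectic vector bundle $E_K$ of rank $2k$ over $K$, there is a regular
Poisson structure on $M$ whose leaves have tangent bundle $f^*E_K$.
\end{corollary}

Indeed, $E_K$ embeds in $\tau$ by general position. The corollary applies to
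every map from a parallelizable manifold to such a complex. It also applies to
the projection of every principal bundle with closed base and compact
structure group of dimension at least $18k+5$.

When the hypothesis fails, the difficulty can be concentrated near a set whose
dimension does not depend on $n$:

\begin{theorem}
\label{thm:skeleton}
Let $\pi$ be any regular bivector field of rank $2k$ on a closed triangulated
manifold $M$, and let $U$ be a neighborhood of the $(18k+5)$-skeleton. There
is a Poisson structure on $M$, of rank $0$ or $2k$ at each point, which is
regular and homotopic to $\pi$ on a neighborhood of $M\setminus U$.
\end{theorem}

Both results come from the following statement, which also controls the
\textbf{Casimirs}, the smooth functions that are constant on the leaves.

\begin{theorem}
\label{thm:casimir}
Let $\pi$ be a regular bivector field of rank $2k$ on an $n$-manifold $M$,
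induced by $f:M\to K\subset\Rr^d$ with $\dim K\le n-18k-5$. Let $M'\subset M$
be open and relatively compact, and let $\delta>0$. Then $\pi|_{M'}$ is
homotopic to a Poisson structure with Casimirs $h=(h_1,\dots,h_d)$ such that
$|h-f|<\delta$.
\end{theorem}

These theorems do not settle the existence problem completely. We cannot treat
small corank, and we cannot remove the hypothesis of Theorem \ref{thm:main}.
The reason for the second limitation is explained in Appendix 2.

The idea of the proof is to pull back a model Poisson structure by a map which
is a local diffeomorphism outside finitely many holes. The model is chosen
\emph{after} the holes, and its leaves are much smaller than they are. There
are four steps:
\begin{description}
\item[Step 1] \emph{Reduction to wrinkles.} The wrinkling theorem of
Eliashberg and Mishachev gives a map from $M$ to a model space whose only
defects are finitely many wrinkles.
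\item[Step 2] \emph{Reduction to symmetric holes.} We replace each wrinkle by
holes that carry free torus actions.
\item[Step 3] \emph{A model with small leaves.} We put on the model space a
Poisson structure of arbitrarily small scale. It pulls back to a Poisson
structure on the complement of the holes.
\item[Step 4] \emph{Filling the holes.} When the scale is small, a bump
function around a hole is close to a Lyapunov function. We make the leaves
spiral along its level sets. This creates a Casimir, which allows us to
interpolate between the model and the torus action.
\end{description}

Each step has its own section. Appendix 1 constructs two periodic objects on
Euclidean space that are used in Steps 2--4. Appendix 2 discusses earlier work
and the origin of the ideas.

\section*{Step 1: Reduction to wrinkles}

We fix the data of Theorem \ref{thm:casimir} and set
\[ p=2k,\qquad q=n-9p-5,\qquad W=(\Rr^4)^p,\qquad Y=\Rr^{4(p+1)+1},\qquad
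T=\Tt^{p+1}.\]
Then $\dim K\le q$, and the vector space
\[ Z=\Rr^q\times\Rr^p\times W\times Y,\qquad\text{with coordinates }(b,x,w,y),\]
has dimension $n$. Let $P$ be a Grassmannian of complex $k$-planes, large
enough to classify $E_K$. Its tautological bundle $\Ee\to P$ is Hermitian,
hence both Euclidean and symplectic. Its real rank is $p$.

\begin{lemma}
\label{lem:base}
There exist a manifold $N$ with a foliation $\F$ of codimension $q$, smooth
maps $\gamma:N\to P$ and $h:N\to\Rr^d$ constant on the leaves, and a map
$f':M\to N$, such that $|h\circ f'-f|<\delta/2$ and
\[ E\cong(\gamma\circ f')^*\Ee,\qquad
\nu\cong f'^*(TN/T\F)\oplus W\oplus Y.\]
\end{lemma}

\begin{proof}
The rank of $\nu_K$ is $q+\dim W+\dim Y$. Since $\dim K\le q$, we have
$\nu_K\cong\nu_0\oplus W\oplus Y$ with $\nu_0$ of rank $q$. Extend $\nu_0$ and
$E_K$ to an open neighborhood of $K$ in $\Rr^d$, and let $N$ be the total space
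of $\nu_0$. Let $h$ be the projection, let $\gamma$ classify $h^*E_K$, and let
$\tau\subset TN$ be a complement to the fibers. Then $TN/\tau\cong h^*\nu_0$.

Thurston's jiggling lemma \cite{Thu} gives an arbitrarily fine smooth
triangulation of a compact neighborhood of $K$ in $N$ such that
$T\Delta\cap\tau=0$ for every simplex $\Delta$ of dimension at most $q$. Let
$K'$ be its $q$-skeleton. A small homotopy moves $f$ to a map $f'$ into $K'$.

We now change $\tau$ and $(\gamma,h)$ by $C^0$-small perturbations, by
induction over the skeleta of $K'$. Suppose that, near the $(j-1)$-skeleton,
$\tau$ is tangent to a foliation on whose leaves $(\gamma,h)$ is constant.
Extend a $j$-simplex $\Delta$ to a $q$-dimensional disk $D$ transverse to
$\tau$. Near $\partial\Delta$, sliding along the leaves is a retraction onto
$D$. Patch it, in coordinates on $D$, with a tubular retraction whose fibers
are tangent to $\tau$ along $D$. This gives a retraction $r$ of a neighborhood
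of $\Delta$ into $D$, with $\ker\d r=\tau$ along $\Delta$.

The fibers of $r$ extend the foliation, and $(\gamma,h)\circ r$ is constant on
them. The new data agree with the old ones on $\Delta$ and near
$\partial\Delta$. They can therefore be cut off by a perturbation so small that
the higher simplices of $K'$ still satisfy $T\Delta\cap\tau=0$. At the end we
replace $N$ by a neighborhood of $K'$.
\end{proof}

Our model space is
\[ \widehat Z=\gamma^*\Ee\times W\times Y .\]
Since $\gamma$ is constant on the leaves of $\F$, we can move along a leaf
while keeping fixed the components in $\Ee$, $W$ and $Y$. This defines a
foliation $\widehat\F$ of codimension $n$ on $\widehat Z$, with normal bundle
\[ \widehat\nu=(TN/T\F)\oplus\gamma^*\Ee\oplus W\oplus Y.\]
A foliation box of $\F$ with transversal $\Rr^q$, together with a unitary frame
of $\Ee$, identifies an open subset of $\widehat Z$ with the product of a
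plaque and $Z$. We call such a subset a \textbf{box}. When a map takes values
in a box, we only record and modify its $Z$-component.

A \textbf{formal chart} is a smooth map $g:M\to\widehat Z$ together with an
isomorphism $G:TM\to g^*\widehat\nu$. It is \textbf{holonomic} on an open set if
$G$ is induced by $\d g$ there. On such a set the $Z$-component of $g$, in any
box, is a local diffeomorphism. A formal chart defines a regular bivector field
on $M$, through the symplectic subbundle $G^{-1}(\Ee)\subset TM$. Homotopic
formal charts define homotopic bivector fields. By Lemma \ref{lem:base}, $\pi$
comes from a formal chart with $g$ a smooth approximation of $(f',0,0,0)$.

A \textbf{wrinkle} is a map of the form
\begin{equation}
\label{eq:wrinkle}
g(u,s)=\varphi\big(u,\zeta(u,s)\big),\qquad \zeta(u,s)=s^3+3(|u|^2-1)s,
\end{equation}
where $(u,s)$ ranges over a neighborhood $\Omega$ of the closed unit ball of
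$\Rr^{n-1}\times\Rr$ and $\varphi$ is an open embedding. Its \emph{regularized
differential} is obtained from $\d g$ by replacing $\partial_s\zeta$ with a
positive function that agrees with it outside a compact subset of $\Omega$. We
use two known results.
\begin{enumerate}[(a)]
\item \emph{Gromov's local $h$-principle} \cite[7.2.1]{EMbook}. A formal
solution of an open, diffeomorphism-invariant differential relation is
homotopic to one that is holonomic near a given polyhedron of positive
codimension. The underlying map can be kept $C^0$-close to the original.
\item \emph{The wrinkling theorem} \cite[1.5A]{EM1}. Consider a fiberwise
isomorphism from the tangent bundle of a compact $n$-manifold to that of
another $n$-manifold, $n\ge2$, which is holonomic near the boundary. It is
homotopic, relative to the boundary, to the regularized differential of a map
which is a local diffeomorphism outside finitely many disjoint wrinkles.
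\end{enumerate}

Triangulate a compact neighborhood of $\overline{M'}$ so finely that $g$ maps
each simplex into a box on which $h$ varies by less than $\delta/4$. Apply (a)
near the $(n-1)$-skeleton, to the relation of transversality to $\widehat\F$.
Then apply (b) inside each $n$-simplex, to the $Z$-component. We obtain:

\begin{proposition}
\label{prop:wrinkles}
The bivector field $\pi|_{M'}$ is homotopic to the one defined by a formal
chart with the following properties. It is defined near $\overline{M'}$ and is
holonomic outside finitely many disjoint open sets. On each of these, $g$ is a
wrinkle with values in a box and $G$ is its regularized differential. Moreover,
$|h\circ g-f|<\delta$.
\end{proposition}

We enlarge $M'$ so that it contains the wrinkles, and from now on we call it
$M$. The image of $g$ is relatively compact. All later changes of $g$ have
compact support and take place in the boxes just chosen, so they preserve the
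estimate $|h\circ g-f|<\delta$.

\section*{Step 2: Reduction to symmetric holes}

A \textbf{symmetric hole} of a formal chart $(g,G)$ is an open set
$U\subset M$ with a free action of $T$ and a compact invariant subset
$C\subset U$, called its \emph{core}, such that:
\begin{enumerate}[(H1)]
\item $g$ maps $U$ into a box, where we write $g=(b,x,w,y)$;
\item the maps $b$, $x$, $w$ are invariant, and $y$ is equivariant for a free
action of $T$ on an open subset of $Y$;
\item $(g,G)$ is holonomic on $U\setminus C$, and $G=\d g$ on the tangent
spaces of the orbits.
\end{enumerate}
The aim of this section is to prove:

\begin{proposition}
\label{prop:holes}
The formal chart of Proposition \ref{prop:wrinkles} is homotopic to one which
has finitely many disjoint symmetric holes and is holonomic outside their
cores.
\end{proposition}

All maps in the proof have the form $g(u,s)=\varphi(u,\zeta(u,s))$, with
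$\zeta$ now an arbitrary function. Thus they immerse the slices
$\{s=\text{const}\}$, with coorientation given by the last coordinate of
$\varphi$. We call $\{\partial_s\zeta\le0\}$ the \emph{bad set}. We always take
$G$ equal to $\d g$ on the slices, with $G(\partial_s)$ positively transverse
to them. Such $G$ form a convex set, and one can choose $G=\d g$ outside any
neighborhood of the bad set. Hence a compactly supported homotopy of $\zeta$
gives a homotopy of formal charts, and we need only keep track of $g$.

We first break the bad set into small pieces.

\begin{lemma}
\label{lem:chop}
After a small compactly supported change of $\zeta$ in \eqref{eq:wrinkle}, the
bad set lies in the interiors of finitely many disjoint cylinders
$D\times[0,1]$. On each of them
\begin{equation}
\label{eq:graph}
g(z,s)=z+t(z,s)\,v ,
\end{equation}
where $Z=Z'\oplus\Rr v$, $D\subset Z'$ is open, and $\partial_st>0$ outside a
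compact subset of $D\times(0,1)$. The hyperplane $Z'$ can be any complement of
$v$.
\end{lemma}

\begin{proof}
Choose $\kappa\ge0$ with compact support in $\Omega$ such that
$\partial_s\zeta+\kappa>0$. Cover the projection of $\supp\kappa$ to
$\Rr^{n-1}$ by finitely many small disks $D_i$, and take a subordinate
partition of unity $\psi_i$. Let $\beta_i\ge0$ be $1$-periodic functions of mean
value $1$, supported in disjoint intervals modulo $1$. Let $B_i$ be a periodic
primitive of $1-\beta_i$. For large $\lambda$ put
\[ \zeta'=\zeta+\lambda^{-1}\sum_i\psi_i(u)\,\kappa(u,s)\,B_i(\lambda s).\]
Then $\zeta'-\zeta$ and $\partial_u(\zeta'-\zeta)$ are $O(\lambda^{-1})$, and
\[ \partial_s\zeta'=(\partial_s\zeta+\kappa)
-\sum_i\psi_i\,\kappa\,\beta_i(\lambda s)+O(\lambda^{-1}),\]
with error supported in $\supp\kappa$. So the new bad set lies in compact
subsets of the interiors of finitely many sets $D_i\times J\subset\Omega$. The
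intervals $J$ are pairwise disjoint and have length at most $\lambda^{-1}$.

On one of these sets, let $v$ be the value at some point of the derivative of
$\varphi$ in its last variable. If the disks were chosen small enough, which is
a condition independent of $\lambda$, then projection along $v$ embeds the
image of each slice in $Z'$. Use this projection $z$, together with $s$, as
coordinates. Then $g$ takes the form \eqref{eq:graph}, and $\partial_st$ has
the sign of $\partial_s\zeta'$. The slices move by $O(\lambda^{-1})$ as $s$
runs through $J$, while $\supp\psi_i$ stays at a fixed distance from
$\partial D_i$. For large $\lambda$, the range of $(z,s)$ therefore contains a
product $D\times J$ around the bad set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:holes}]
We work in one cylinder. Write $Y=Y'\oplus\ell$, where $\ell$ is a line
containing the $Y$-component of $v$ and $Y'\cong\Rr^{4(p+1)}$. Let $Z''$ be a
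complement of $v$ in $\Rr^q\times\Rr^p\times W\times\ell$, and take
$Z'=Z''\oplus Y'$.

Apply Proposition \ref{prop:periodic}(ii) of Appendix 1 to $Y'$, and rescale by
a small factor. We get functions $0=a_0,a_1,\dots,a_m=1$ with values in
$[0,1]$, open sets $U_j\subset Y'$ with free $T$-actions, and maps
$c_j:Y'\to Y'$ as close to the identity as we wish. The support of
$a_j-a_{j-1}$ lies in $U_j$, and $a_{j-1}$, $a_j$, $c_j$ are invariant on
$U_j$. The number $m$ does not depend on the scale. We extend all of this to
$Z'$, with $T$ and the $c_j$ acting trivially on $Z''$.

Put $t_0=t(\cdot,0)$ and $t_1=t(\cdot,1)$. Since $t_0<t_1$ outside a compact
set, there is $\kappa\ge0$ with compact support in $D$ such that
$t_0-\kappa<t_1$. Choose compact sets $A\subset\operatorname{int}A'$,
$A'\subset D$, such that the interior of $A$ contains $\supp\kappa$ and the
projection of the bad set. Choose $\tau>0$ with $t_0-\kappa+(m+1)\tau<t_1$ on
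$A'$. On $A'$ define
\begin{align*}
\lambda_j&=t_0\circ c_j-a_{j-1}\cdot(\kappa\circ c_j)+j\tau,\\
\mu_j&=t_0\circ c_j-a_{j}\cdot(\kappa\circ c_j)+j\tau
\qquad(1\le j\le m).
\end{align*}
When the scale is small, $\mu_j-\lambda_j$ is supported in $A$, and
\begin{equation}
\label{eq:order}
t_0<\lambda_1,\qquad \mu_j<\lambda_{j+1},\qquad \mu_m<t_1 .
\end{equation}

Take disjoint closed intervals $I_1<\dots<I_m$ in $(0,1)$. On $A'\times I_j$
put
\[ \tilde t=\lambda_j+\beta_j(s)(\mu_j-\lambda_j)+\tau's ,\]
where $\beta_j$ equals $0$ near the left end of $I_j$ and $1$ near the right
end, and $\tau'>0$ is very small. By \eqref{eq:order}, $\tilde t$ extends to
$A'\times[0,1]$ with $\partial_s\tilde t>0$ outside the $I_j$ and with
$\tilde t=t$ near $s=0,1$. Replace $t$ by $\chi\tilde t+(1-\chi)t$, where
$\chi(z)$ is a cut-off function supported in $\operatorname{int}A'$ and equal
to $1$ near $A$. Over $A'\setminus A$ both functions increase with $s$, so the
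new bad set lies in the union of the compact sets
\[ \supp(\mu_j-\lambda_j)\times\supp\beta_j'
\ \subset\ (Z''\times U_j)\times I_j .\]

The torus acts freely on the right hand side, preserving $\lambda_j$ and
$\mu_j$. So each of these compact sets is invariant, and the new function $t$
is invariant near it. We take disjoint invariant neighborhoods of them as
holes, and smaller compact invariant neighborhoods as cores. By
\eqref{eq:graph} and the choice of $Z'$, the action changes only the
$Y'$-component of $y$, which gives (H2). The orbits lie in slices, so $G$ can
be chosen to satisfy (H3).
\end{proof}

\section*{Step 3: A model with small leaves}

We now cut the fibers of $\Ee$ into small cells. On the walls of the cells
some directions are lost, and we replace them by directions in an auxiliary
copy of $\Rr^p$. Let $\Bb\subset\Ee$ be the bundle of closed balls of a fixed
radius, so large that its interior contains the closure of the image of the
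$\Ee$-component of $g$.

\begin{proposition}
\label{prop:cells}
For every $\eps>0$ there exist a smooth fiber-preserving map
$c_{\Ee}:\Bb\to\Ee$ with $|c_{\Ee}(x)-x|\le p\eps$, and linear maps
\[ \rho_s(x):\Ee_\gamma\to\Ee_\gamma,\qquad
\Theta_s(x):\Ee_\gamma\to\Rr^p\qquad(\gamma\in P,\ x\in\Bb_\gamma,\ s\in[0,1]),\]
smooth in all variables, with the following properties. We write $\rho=\rho_1$
and $\Theta=\Theta_1$, and for $e\in\Ee_\gamma$ we view $\rho(e)$ as a vector
field and $\Theta(e)$ as a function on $\Bb_\gamma$.
\begin{enumerate}[(i)]
\item $(\rho_s,\Theta_s)$ is injective everywhere, and
$(\rho_0,\Theta_0)=(\id,0)$.
\item $[\rho(e),\rho(e')]=0$ and
$\rho(e)\,\Theta(e')=\rho(e')\,\Theta(e)$ for all $e,e'\in\Ee_\gamma$.
\item $\d c_{\Ee}(\rho(e))=0$.
\end{enumerate}
\end{proposition}

A \emph{grid} over a subset of $P$ consists of an orthonormal frame
$n_1,\dots,n_p$ of $\Ee$, defined near that subset, and a vector $a\in\Rr^p$.
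Its hyperplanes are given by $\langle n_i,x\rangle\in a_i+\eps\Zz$. A
collection of grids is \emph{generic} at $\gamma$ if, for each
$x\in\Bb_\gamma$, the normals of all their hyperplanes through $x$ are linearly
independent. Since $\Bb_\gamma$ is compact, this is an open condition on
$\gamma$.

\begin{lemma}
\label{lem:grids}
There is a finite open cover of $P$, with a grid over each member, such that
the grids of the members containing $\gamma$ are generic at $\gamma$, for every
$\gamma\in P$.
\end{lemma}

\begin{proof}
We construct finite families $\mathcal O_1,\mathcal O_2,\dots$ of open sets,
with grids over their closures, so that at stage $j$:
\begin{itemize}
\item the members of each family are disjoint;
\item if we select at most one member from each family, their grids are generic
on the intersection of their closures;
\item the points not yet covered lie in a compact subpolyhedron $P_j$ of
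dimension at most $\dim P-j$.
\end{itemize}
We start with $P_0=P$. Given $\gamma\in P_j$, choose a frame near $\gamma$. For
almost every $a$, the resulting grid can be added to each selection whose
closures contain $\gamma$ without losing genericity at $\gamma$. Indeed, a
failure would give a linear relation involving a new normal, and hence a
nontrivial affine equation for $a$ from a countable list. The same grid then
works on a neighborhood of $\gamma$ that misses the remaining closures.

Subdivide $P_j$ until each simplex lies in such a neighborhood. Thicken the
open simplices of dimension $\dim P-j$ to disjoint open sets with closures in
these neighborhoods. This is the family $\mathcal O_{j+1}$, and $P_{j+1}$ is the
lower skeleton. After $\dim P+1$ stages everything is covered.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cells}]
Let $\psi_O$ be a partition of unity subordinate to the cover of Lemma
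\ref{lem:grids}. Let $\chi_O:P\to[0,1]$ have compact support in $O$ and equal
$1$ on $\supp\psi_O$. Let $\beta:\Rr\to[0,1]$ have compact support and equal $1$
on $[-1,1]$. To a hyperplane $H=\{\langle n_H,x\rangle=a_H\}$ of the grid over
$O$ we attach the function
\[ \mu_H(\gamma,x)=\chi_O(\gamma)\,
\beta\big((\langle n_H,x\rangle-a_H)/\eta\big).\]
Only finitely many of these are nonzero on $\Bb$. By compactness, if $\eta>0$
is small, then at each point of $\Bb$ the normals $n_H$ with $\mu_H\ne0$ are
independent. In particular there are at most $p$ of them.

Given $e\in\Ee_\gamma$, consider the linear system
\begin{equation}
\label{eq:system}
\xi+\sum_Ht_Hn_H=e,\qquad (1-s\mu_H)\,t_H=s\mu_H\langle n_H,\xi\rangle ,
\end{equation}
in the unknowns $\xi\in\Ee_\gamma$ and $t_H\in\Rr$. The second equation implies
that $t_H\langle n_H,\xi\rangle\ge0$, and that $t_H=0$ when $\mu_H=0$. If
$e=0$, pairing the first equation with $\xi$ gives $\xi=0$, and then all $t_H$
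vanish by independence. So \eqref{eq:system} has a unique solution, smooth in
$(\gamma,x,s)$. Choose vectors $v_H\in\Rr^p$, any $p$ of which are independent,
and put
\[ \rho_s(e)=\xi,\qquad \Theta_s(e)=\sum_Ht_Hv_H .\]
If both vanish then all $t_H$ vanish, since at most $p$ of them can be nonzero.
Hence $e=0$, which proves (i).

Fix $\gamma$ and $s<1$. The function $s\mu_H/(1-s\mu_H)$ depends only on
$\langle n_H,x\rangle$. Let $\Lambda_H$ be a primitive in that variable, and put
\[ \sigma(x)=x+\sum_H\Lambda_Hn_H,\qquad \vartheta(x)=\sum_H\Lambda_Hv_H .\]
Then \eqref{eq:system} says that $\rho_s=(\d\sigma)^{-1}$ and
$\Theta_s=\d\vartheta\circ\rho_s$. In the local coordinates $\sigma$, the fields
$\rho_s(e)$ are constant and the functions $\Theta_s(e)$ are the partial
derivatives of $\vartheta$. So the identities in (ii) hold for $s<1$, and by
continuity for $s=1$.

Finally, for the grid $(n_i,a)$ over $O$, choose smooth functions
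$\kappa_{O,i}$ with $|\kappa_{O,i}(t)-t|\le\eps$, whose derivatives are
supported within $\eta$ of $a_i+\eps\Zz$. Put
\[ c_{\Ee}(x)=\sum_O\psi_O(\gamma)\sum_i
\kappa_{O,i}\big(\langle n_i,x\rangle\big)\,n_i .\]
Wherever $\psi_O\kappa_{O,i}'\neq0$, some hyperplane with normal $n_i$ has
$\mu_H=1$. There \eqref{eq:system} gives $\langle n_i,\rho(e)\rangle=0$, which
proves (iii).
\end{proof}

Next we realize the auxiliary $\Rr^p$ inside $W$. Let $X$ be the periodic
vector field without zeros on $\Rr^4$ given by Proposition
\ref{prop:periodic}(i). For $w=(w_1,\dots,w_p)\in W$ let
\[ X_i(w)=X(w_i/\eps),\]
a vector field along the $i$-th factor. The fields $X_1,\dots,X_p$ commute and
are independent at every point.

Let $(g,G)$ be as in Proposition \ref{prop:holes}. We write $\gamma$ and $h$
also for the composite maps from $M$ to $P$ and to $\Rr^d$. Using $G^{-1}$, we
regard $\rho_s(e)$ and $X_i$ as tangent vectors to $M$. By (i),
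\begin{equation}
\label{eq:anchor}
A_s:\gamma^*\Ee\to TM,\qquad A_s(e)=\rho_s(e)+\sum_{i=1}^p\Theta_s^i(e)X_i ,
\end{equation}
is a path of monomorphisms. Each monomorphism of $\gamma^*\Ee$ into $TM$
defines a regular bivector field, and $A_0$ defines the one attached to $(g,G)$.

Call a monomorphism $A:\gamma^*\Ee\to TM$ \textbf{flat} on an open set if
$\d\gamma\circ A=0$ and $\d h\circ A=0$ there, and the vector fields $A(e)$,
for local sections $e$ of $\Ee\to P$, commute. Since $\gamma$ is then a first
integral, it suffices to check commutativity on one frame. In a symplectic
frame the associated bivector field is
\[ A(e_1)\wedge A(e_2)+\dots+A(e_{2k-1})\wedge A(e_{2k}).\]
So a flat monomorphism defines a Poisson structure for which $h$ is a Casimir
map. By (ii), $A_1$ is flat wherever $(g,G)$ is holonomic, that is, outside the
cores of the holes.

\section*{Step 4: Filling the holes}

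The scale $\eps$ is still at our disposal.

\begin{proposition}
\label{prop:fill}
Let $U$ be a symmetric hole. For all sufficiently small $\eps$, the
monomorphism $A_1$ is homotopic, through monomorphisms and with compact support
in $U$, to one that is flat on $U$.
\end{proposition}

We work in the box of (H1). There $\Ee$ is trivialized, and $e$ will denote a
constant vector in $\Rr^p$. Let $V_0,\dots,V_p$ generate the action of $T$. By
(H2), on $U\setminus C$ the vector fields $\rho(e)$, $X_i$ and $V_l$ all
commute, and the functions $\Theta^i(e)$ are killed by the $X_j$ and the $V_l$.
Put
\[ X_+=X_1+\dots+X_p,\qquad
\eta=\big(b,c_{\Ee}(x),y\big):U\to\Rr^q\times\Rr^p\times Y .\]
The map $\eta$ is equivariant. On $U\setminus C$ it is constant along the fields
$\rho(e)$ and $X_i$.

Choose an invariant function $r:U\to[0,1]$ with compact support, equal to $1$
near $C$. It does not depend on $\eps$. Let $S=\{1/8<r<7/8\}$, so that
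$\overline S$ is a compact subset of $U\setminus C$.

\begin{lemma}
\label{lem:lyapunov}
For small $\eps$ there is an invariant smooth function $F:S\to\Rr$ such that:
\begin{enumerate}[(a)]
\item $|F-r|<1/24$;
\item $\rho(e)F=0$ and $X_+F\ge0$;
\item on each fiber of $\eta$, the function $F$ takes only finitely many values
at the zeros of $X_+F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$, $\Gamma$, $\mathcal U$ and $c$ be as in Proposition
\ref{prop:periodic}(i). Define
\[ c_W(w)=\big(\eps\,c(w_i/\eps)\big)_{i=1}^p,\qquad
\Lambda(w)=\eps\sum_{i=1}^pL(w_i/\eps).\]
The map $(b,x,w,y)\mapsto(b,c_{\Ee}(x),c_W(w),y)$ moves points by $O(\eps)$, and
$g$ is a local diffeomorphism near $\overline S$. For small $\eps$ we can
therefore lift the straight line homotopy from the identity to this map. We get
a smooth map $\hat c$ from $S$ into a fixed compact subset of $U\setminus C$,
within $O(\eps)$ of the inclusion, such that
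\begin{equation}
\label{eq:lift}
g\circ\hat c=\big(b,c_{\Ee}(x),c_W(w),y\big).
\end{equation}
It is equivariant, by (H2) and the uniqueness of lifts.

By Proposition \ref{prop:cells}(iii), $\rho(e)(r\circ\hat c)=0$. The
differential of $c_W$ is bounded independently of $\eps$, so
$|X_+(r\circ\hat c)|\le C_0$ with $C_0>0$ independent of $\eps$. Let $S_0\subset S$
be the set where all $w_i/\eps$ lie in $\mathcal U$. On $S_0$ the map $c_W$ is
locally constant, so $X_+(r\circ\hat c)=0$ there. On the other hand,
\[ X_+\Lambda=\sum_i(XL)(w_i/\eps)\ge0 ,\]
and by periodicity $X_+\Lambda\ge C_1$ outside $S_0$, with $C_1>0$ independent
of $\eps$. Put
\[ F=r\circ\hat c+(2C_0/C_1)\,\Lambda .\]
Then $F-r=O(\eps)$ and (b) holds. Moreover, $X_+F$ vanishes exactly where all
$w_i/\eps$ lie in $\Gamma$.

The function $w$ is bounded on $S$, so on this zero set $\Lambda$ and $c_W(w)$
take finitely many values. If $\eta$ is also fixed, then $g\circ\hat c$ takes
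finitely many values, by \eqref{eq:lift}. The same is then true of $\hat c$,
because $g$ has finite fibers on compact subsets of $U\setminus C$. This proves
(c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
\emph{Walls.} The set $F^{-1}[1/3,2/3]$ is compact, by (a). So by (c), each point
of $\eta(\overline S)$ has a relatively compact open neighborhood $O$ and an
open interval $I\subset(1/3,2/3)$ such that
\[ X_+F>0\quad\text{on}\quad \eta^{-1}(\overline O)\cap F^{-1}(\overline I).\]
As $F$ and $X_+$ are invariant, we may take $O$ invariant. Finitely many such
sets $O_j$ cover $\eta(\overline S)$. Shrink the corresponding intervals $I_j$
until their closures are disjoint, and pick $\ell_j\in I_j$.

The hypersurface $H_j=\eta^{-1}(O_j)\cap F^{-1}(\ell_j)$ is transverse to
$X_+$. For small $\iota>0$, the flow of $X_+$ embeds a collar
\[ H_j\times(-3\iota,3\iota)\subset F^{-1}(I_j),\qquad X_+=\partial_s .\]
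These collars are disjoint. The fields $\rho(e)$ and $V_l$ are tangent to $H_j$
and commute with $X_+$, so they kill $s$. The fields $X_i$ also commute with
$X_+$, so on the collar
\[ X_i=\overline X_i+f_i\,\partial_s ,\]
where $\overline X_i$ is a vector field and $f_i=X_is$ is a function on $H_j$.
The functions $f_i$ are killed by $\rho(e)$ and $V_l$.

\emph{Spiraling.} Choose invariant functions $\psi_j\ge0$ with compact support
in $O_j$ such that $\sum\psi_j=1$ on $\eta(\overline S)$. Choose invariant
functions $\chi_j$ with values in $[0,1]$ and compact support in $O_j$, equal to
$1$ on $\supp\psi_j$. Let $\beta:\Rr\to[0,1]$ be supported in
$[-2\iota,2\iota]$ and equal to $1$ on $[-\iota,\iota]$. On the $j$-th collar
put, for $t\in[0,1]$,
\[ \alpha=\chi_j(\eta)\beta(s),\qquad
D_t=(1-t\alpha)\,\partial_s+t\alpha\,V_0,\qquad
X_i^t=\overline X_i+f_iD_t .\]
Outside the collars put $X_i^t=X_i$. These are smooth vector fields on $U$.

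The function $\alpha$ is killed by $\overline X_i$, $\rho(e)$ and $V_l$, and all
these fields commute with $\partial_s$ and $V_0$. So they commute with $D_t$.
Also $D_tf_i=0$. Therefore
\[ [X_i^t,X_{i'}^t]=[\overline X_i,\overline X_{i'}]
+\big(\overline X_if_{i'}-\overline X_{i'}f_i\big)D_t .\]
For $t=0$ the left side vanishes, hence so do the bracket and the coefficient on
the right. Thus on $U\setminus C$ the $X_i^t$ commute for every $t$. They also
commute with $\rho(e)$ and $V_l$, and they kill $b$ and $x$. It follows from
Proposition \ref{prop:cells}(ii) that the fields
\[ B_t(e)=\rho(e)+\sum_i\Theta^i(e)X_i^t\]
commute on $U\setminus C$ with each other and with the $V_l$.

\emph{A Casimir.} Define $\theta_j:S\cap\eta^{-1}(O_j)\to[0,1]$ as follows. On
the $j$-th collar it is a smooth function of $s$, equal to $0$ for
$s\le-\iota$ and to $1$ for $s\ge\iota$. Elsewhere it is $0$ if $F<\ell_j$ and
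$1$ if $F>\ell_j$. The function
\[ \phi=\sum_j\psi_j(\eta)\,\theta_j:S\to[0,1]\]
is smooth. It equals $0$ where $r<1/4$ and $1$ where $r>3/4$, and we extend it
by these constants to $U$.

It is clearly killed by $\rho(e)$ and $V_l$. It is also killed by the $X_i^1$.
Indeed, $X_i^1$ kills $\psi_j(\eta)$ because $\psi_j$ is invariant. The function
$\theta_j$ is locally constant outside the part $|s|\le\iota$ of the $j$-th
collar, and on that part
\[ \psi_j(\eta)\,X_i^1\theta_j=\psi_j(\eta)\,f_i\,(1-\alpha)\,\theta_j'(s)=0 .\]

\emph{Interpolation.} Put $V(e)=\sum_{l=1}^pe_lV_l$ and
\[ \widetilde A_t(e)=(1-t\phi)\,B_t(e)+t\phi\,V(e).\]
Then $\widetilde A_0=A_1$, and $\widetilde A_t=A_1$ outside a compact subset of
$U$. Near $C$ we have $\widetilde A_1=V$. On $U\setminus C$ the fields $B_1(e)$
and $V(e')$ all commute and kill $\phi$. So the fields $\widetilde A_1(e)$ commute
on all of $U$. They kill $b$, hence also $\gamma$ and $h$. Thus
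$\widetilde A_1$ is flat, once we know that it is injective.

It remains to check that every $\widetilde A_t$ is injective. By (H2) and (H3), the
sum
\[ G^{-1}(\Ee)\oplus\langle X_1,\dots,X_p\rangle\oplus\langle V_0\rangle
\oplus\langle V_1,\dots,V_p\rangle\]
is direct at each point of $U$. On a collar, $X_i^t$ is the image of $X_i$ under
the linear map that fixes $\langle X_1,\dots,X_p\rangle\cap\ker\d s$ and sends
$\partial_s$ to $D_t$. This map is injective, since $D_t$ either equals
$\partial_s$ or has a nonzero $V_0$-component. So the $X_i^t$ are independent,
and $B_t$ is injective by Proposition \ref{prop:cells}(i). Now $B_t$ takes
values in the first three summands and $V$ in the last one. Hence every convex
combination of $B_t$ and $V$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:casimir}]
By Propositions \ref{prop:wrinkles} and \ref{prop:holes} and the path
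\eqref{eq:anchor}, $\pi$ is homotopic to the bivector field of $A_1$, for any
$\eps$. There are finitely many holes, and they are disjoint. So for small
$\eps$ we can apply Proposition \ref{prop:fill} to all of them. The resulting
monomorphism $A$ is flat everywhere. It defines a Poisson structure with
Casimirs $h$, and $|h-f|<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $M'=M$ in the preceding proof. The map $\gamma$ is constant on each leaf.
The fields $A(e)$, $e\in\Ee_\gamma$, form a commuting frame of the leaf, and
they are complete because the fibers of $\gamma$ are compact. So the leaf is the
quotient of the symplectic vector space $\Ee_\gamma$ by a discrete subgroup. In
particular its second homotopy group vanishes. A Poisson manifold all of whose
leaves have this property has trivial monodromy groups, and is therefore
integrable \cite{CrFe2}.
\end{proof}

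\begin{proof}[Proof of Theorem \ref{thm:skeleton}]
Let $\Sigma$ be the $(18k+5)$-skeleton. We may assume that $\Sigma\ne M$. Then
$M\setminus\Sigma$ deformation retracts onto the dual complex $K_0$, which has
dimension $n-18k-6$. Choose a continuous function $u:M\to[0,1]$ that vanishes
near $\Sigma$ and equals $1$ outside $U$. On $M\setminus\Sigma$, the field $\pi$
is induced by the map to $K_0\times[0,1]$ whose components are the retraction
and $u$.

Theorem \ref{thm:casimir} gives a Poisson structure $\pi'$ on $\{u>1/4\}$,
homotopic to $\pi$, with a Casimir $u'$ such that $|u'-u|<1/8$. Let $\chi$ be a
smooth function equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[3/4,\infty)$.
Then $\chi(u')\pi'$ is Poisson and extends by zero to $M$. It equals $\pi'$ on
$\{u>7/8\}$.
\end{proof}

\section*{Appendix 1: A technical result on periodic functions}

Here \emph{periodic} means invariant under integer translations. A
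\textbf{collapse} of a Euclidean space is a smooth self-map $c$ such that
$c-\id$ is periodic. The rescaled maps $\eps\,c(\cdot/\eps)$ then converge
uniformly to the identity, and their differentials stay bounded.

\begin{proposition}
\label{prop:periodic}
\leavevmode
\begin{enumerate}[(i)]
\item On $\Rr^4$ there exist a periodic vector field $X$ without zeros and a
periodic function $L$ with $XL\ge0$. The zero set $\Gamma$ of $XL$ is a locally
finite union of disjoint circles, and $L$ is constant on each of them. There is
a collapse $c$ that is locally constant on a periodic open neighborhood
$\mathcal U$ of $\Gamma$.
\item On $\Rr^{4l}$, for each $l\ge1$, there exist smooth periodic functions
$0=a_0,a_1,\dots,a_m=1$ with values in $[0,1]$, open sets $U_1,\dots,U_m$ with
free $\Tt^l$-actions, and collapses $c_1,\dots,c_m$, such that
$\supp(a_j-a_{j-1})\subset U_j$ and the restrictions of $a_{j-1}$, $a_j$, $c_j$
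to $U_j$ are invariant.
\end{enumerate}
\end{proposition}

Call a function \emph{round} if its critical set consists of finitely many
circles, each with a neighborhood $S^1\times(\text{disk})$ on which the function
is a constant plus a nondegenerate quadratic form on the disk. A decomposition
into round handles $S^1\times D^i\times D^j$ gives a round function whose
critical circles are the cores $S^1\times0\times0$, just as in Morse theory
\cite{Asi}. We need critical circles that lift to circles in $\Rr^4$.

\begin{lemma}
\label{lem:round}
There is a round function on $\Tt^4$ all of whose critical circles are
null-homotopic.
\end{lemma}

\begin{proof}
We start in dimension three. In the boundary of a solid torus $V$ take two
disjoint annuli: $A_1$ around a longitude, and $A_2$ around a small circle
bounding a disk. Attach a round $1$-handle along $A_1\cup A_2$ in such a way that
the result $Q$ is orientable.

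We claim that $Q$ is a solid torus. Take a properly embedded disk
$\Delta\subset V$ that cuts off a small ball $B$, with $A_2\subset\partial B$ and
with $B$ disjoint from $A_1$ and from the core of $V$. The rest of $V$ is a solid
torus $V'$. The round handle is an annulus times an interval, so together with
$B$ it forms a $2$-handle attached to $V'$ along $A_1$. As $A_1$ is longitudinal,
cutting $Q$ along $\Delta$ gives a ball. This proves the claim. The cores of $V$
and of the round handle lie in that ball, so they are null-homotopic in $Q$.

We thus obtain a round function $\ell(\theta,z)$ on $S^1\times\Rr^2$, equal to
$|z|^2$ for $|z|\ge1$, with two critical circles, both null-homotopic.

Now pull back a Morse function on $\Tt^3$ to $\Tt^4=S^1\times\Tt^3$. A
nondegenerate quadratic form in three variables is definite on some plane. So
near each critical circle, up to a constant and an overall sign, this function
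is $|z|^2\pm u^2$, with $z\in\Rr^2$ and $u\in\Rr$. Replace it by
\[ |z|^2+\beta(u)\big(\lambda^2\ell(\theta,z/\lambda)-|z|^2\big)\pm u^2 ,\]
where $\beta$ is a cut-off function equal to $1$ near $0$. The expression in
parentheses is $O(\lambda^2)$ and is supported in $|z|\le\lambda$. For small
$\lambda$, the derivative in $u$ therefore vanishes only at $u=0$. So the new
critical circles are those of $\ell$, and the new function is round.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:periodic}]
A tubular neighborhood of a null-homotopic circle in $\Tt^4$ lifts to disjoint
copies of itself in $\Rr^4$. On one copy put $c(y)=y+\chi(y)(y_0-y)$, where $y_0$
is a point and $\chi$ is a cut-off function equal to $1$ on a slightly smaller
tube. Extend $c-\id$ periodically, and by zero elsewhere. This is a collapse,
locally constant over the smaller tube. The same construction applies to
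finitely many disjoint tubes.

(i) Let $L$ be as in Lemma \ref{lem:round}. Add to its gradient the rotation
fields of the tubes around the critical circles, multiplied by cut-off
functions. The resulting field $X$ has no zeros, and $XL=|\nabla L|^2$. Lift
$X$ and $L$ to $\Rr^4$.

(ii) Suppose first that $l=1$. Say that two functions on $\Tt^4$ differ by a
\emph{round move} if their difference has compact support in a tube around a
null-homotopic circle, and both are invariant under the rotation of that tube.
We need a finite sequence of round moves from $0$ to $1$. It is enough to find a
sequence that also uses composition with diffeomorphisms. Indeed, such a step
can be deleted by composing all later functions with the inverse diffeomorphism.
This takes round moves to round moves and fixes the constant $1$.

After adding small constants near the critical circles, we may assume that their
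critical values are distinct. For small $\tau>0$, let $\chi:\Rr\to[0,1]$ equal $1$
on $(-\infty,-\tau]$ and $0$ on $[\tau,\infty)$. The function $\chi(L-t)$ is $0$
for $t\ll0$ and $1$ for $t\gg0$. As long as $[t-\tau,t+\tau]$ meets no critical
value, varying $t$ changes it only by a diffeomorphism, obtained from the
gradient flow.

To cross a critical value $t_0$, take an invariant bump function $\psi$ supported
in a thin tube around the critical circle and equal to $1$ near it. We choose
these bump functions before $\tau$. Then $L'=L-4\tau\psi$ has the same critical
points as $L$, but the value $t_0$ has become $t_0-4\tau$. The functions
\[ \chi(L-t_0+2\tau)\qquad\text{and}\qquad\chi(L'-t_0+2\tau)\]
differ by a round move. For the second one, the interval
$[t_0-3\tau,t_0-\tau]$ lies above the lowered critical value. So it is related by
a diffeomorphism to $\chi(L'-t)$, where $t$ is halfway between $t_0$ and the next
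critical value, or $t=t_0+1$ if there is none. Since the tube is thin,
$\chi(L'-t)=\chi(L-t)$, and we can continue. Lifting the functions and the tubes to
$\Rr^4$ settles the case $l=1$.

Finally, given data $(a_j,U_j,c_j)$ on $\Rr^{4l}$ and $(a_i',U_i',c_i')$ on
$\Rr^4$, consider the functions
\[ a_{j-1}(y)+\big(a_j(y)-a_{j-1}(y)\big)\,a_i'(y'),\]
ordered lexicographically in $(j,i)$. The nonzero consecutive differences are
$(a_j-a_{j-1})(a_i'-a_{i-1}')$. With the sets $U_j\times U_i'$, the product actions
and the collapses $c_j\times c_i'$, they give the case $l+1$.
\end{proof}

\section*{Appendix 2: Historical remarks}

In rank two the leafwise $2$-form is automatically closed, so the existence
problem is a problem about foliations. Thurston \cite{Thu} showed that in
codimension at least two every field of $2$-planes is homotopic to a foliation. In
maximal rank it is the existence problem for symplectic forms, which Gromov solved
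for open manifolds (see \cite{EMbook}).

The intermediate ranks were taken up by Bertelson. She found foliations with
leafwise nondegenerate $2$-forms but no leafwise symplectic forms \cite{Ber1}, and
she proved an $h$-principle under a strong openness condition on the leaves
\cite{Ber2}. Fernandes and Frejlich \cite{FeFr} allowed the foliation to move. They
showed that on an open manifold a regular bivector field is homotopic to a Poisson
structure exactly when its image is homotopic to a foliation. In particular this
holds when the manifold has the homotopy type of a complex of dimension at most
$n-2k+1$. Theirs is the closest earlier result to Theorem \ref{thm:main}. Their
proof compresses the manifold into a neighborhood of a subcomplex, which is
impossible when it is closed. Here only the classifying map is compressed.

On closed manifolds, a notable example is Mitsumatsu's leafwise symplectic form on
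Lawson's foliation of $S^5$ \cite{Mit}. Mukherjee \cite{Muk} considers an
$h$-principle on closed manifolds in which the symplectic foliation is allowed to
be singular. Cavalcanti and M\u{a}rcu\c{t} \cite{CaMa} construct compactly supported
Poisson structures, a question related to Theorem \ref{thm:skeleton}.

Several ingredients of our proof are borrowed. Lemma \ref{lem:base} is Thurston's
method of jiggling and civilization. The plan of producing wrinkles and then
removing them is that of Eliashberg and Mishachev in their proof of Thurston's
theorem \cite{EM3}. Step 2 is modeled on the reduction of arbitrary holes to
standard ones by Borman, Eliashberg and Murphy \cite{BEM}, and it uses Asimov's
round handles \cite{Asi}. The fields $\rho(e)$ are the columns of an inverse Hessian
that degenerates along hyperplanes, as in toric K\"ahler geometry \cite{Gui}. Flows
without zeros whose recurrence is confined to small sets go back to Wilson
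\cite{Wil}, and flows with uniformly bounded orbits were built by Kuperberg and Reed
\cite{KuRe}. The use of Lyapunov functions follows Conley \cite{Con}, and the
spiraling in Step 4 is Reeb's turbulization.

We end with what is not proved. The constant $18k+5$ has not been optimized. A more
serious point is that some hypothesis on the classifying map is built into the
method. The bundle $E$ of each Poisson structure we construct is pulled back by a
map $\gamma$ that is constant on the leaves, and so has rank at most $n-2k$. Hence all
products of real Chern classes of $E$ of degree greater than $n-2k$ vanish. Bivector
fields for which $E$ has a nonzero Chern number are thus out of reach of this
construction. For these we obtain only Theorem \ref{thm:skeleton}, and we do not know
whether the remaining singular set can be removed.

\end{document}
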